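\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=2.8cm,vmargin=2cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\II}{\mathrm{II}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Adm}{\mathcal{A}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\title[Configurations of holes and free boundary minimal surfaces]{Energies of configurations of holes and free boundary minimal surfaces in convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
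\subjclass[2020]{53A10 (49Q05, 49Q10, 58E20)}
\keywords{Free boundary minimal surfaces, harmonic maps, stress-energy tensor, perforated domains}

\begin{document}

\begin{abstract}
We prove that every smooth convex body in $\R^3$ contains, for each large enough $k$, an embedded free boundary minimal surface of genus zero with exactly $k$ boundary components, and that these surfaces converge to the boundary of the body. This answers in dimension three a question of Karpukhin and Stern, who had treated the ball. No symmetry, genericity or strict convexity is assumed. We attach an energy to each configuration of holes in the boundary by minimising a Dirichlet energy outside the holes. For configurations of almost maximal energy the minimising map is unique, and for a maximal configuration its stress-energy tensor vanishes.
\end{abstract}

\maketitle

\section{Introduction}

We fix a compact convex set $P\subset\R^3$ with non-empty interior and smooth boundary $S$. A compact surface $\Sigma\subset P$ with $\Sigma\cap S=\partial\Sigma$ is a \emph{free boundary minimal surface} when its mean curvature vanishes and it meets $S$ orthogonally. A conformal parametrisation $u$ of such a surface is a critical point of the \emph{Dirichlet energy}
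\[
\int_\Sigma\frac{\abs{Du}^2}{2}
\]
among maps with boundary values in $S$, and the energy is also critical with respect to the conformal structure of the domain.

Minimising the area produces no such surface in a convex body, and other methods give limited control on the topology. Struwe \cite{Struwe} obtained a branched disk and Gr\"uter and Jost \cite{GJ} an embedded one. When $P$ is strictly convex, Maximo, Nunes and Smith \cite{MNS} obtained an embedded annulus. Wang \cite{Wang} proved that there are infinitely many embedded solutions, without prescribing their topology.

Much more is known for the ball. Fraser and Schoen \cite{FS} showed that metrics maximising the first Steklov eigenvalue give free boundary minimal surfaces, which are embedded in genus zero. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} realised in this way every orientable topological type. Following Girouard and Lagac\'e \cite{GL}, Karpukhin and Stern \cite{KS} proved that the maximisers of genus zero converge to the boundary sphere when the number of boundary components grows. Kapouleas and Zou \cite{KZ} glued symmetric examples with the same behaviour. These arguments use either the spectral characterisation of the ball or its symmetries. Karpukhin and Stern asked whether \emph{every smooth convex domain} contains free boundary minimal hypersurfaces that approach its boundary as varifolds \cite[Open Question 7]{KS}. The closest result without symmetry that we know concerns closed surfaces: Chu and Stern \cite{CS} constructed doublings in generic three-manifolds from minimisers of a Coulomb energy.

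\medskip

We answer this question in $\R^3$, with embedded surfaces of prescribed topology. \emph{For every large enough $k$, the body $P$ contains an embedded free boundary minimal surface of genus zero with exactly $k$ boundary components, and these surfaces converge to $S$ with multiplicity one as $k\to\infty$} (Theorem~\ref{thm_main}). The threshold on $k$ is not explicit, and we do not treat the question in higher dimensions.

The strategy comes from the work of Monteil, Rodiac and Van Schaftingen \cite{MRVS} on renormalised energies, which extends that of Bethuel, Brezis and H\'elein \cite{BBH} to targets where no explicit formula is available. They define the energy of a configuration of singularities through the least Dirichlet energy of constrained maps outside small holes. They compare configurations by deforming the domain, and they show that the stress-energy tensor of a minimising map gives a superdifferential of this energy \cite[\S\S 2.3, 4 and 8.4]{MRVS}. An optimal configuration thus makes the residues of the Hopf differential vanish. We apply this scheme to holes in $S$ and to maps that send the boundaries of the holes into $S$ (Definition~\ref{def_energy}). The holes keep a positive size, so that no divergent term has to be removed. Their shape is free, so that optimality makes the whole Hopf differential vanish.

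The main difference is that the energy of the holes has to be \emph{maximised}, as the conformal class is in \cite{FS}. A superdifferential gives no equation at a maximum, and we need the minimising map to be unique. This has to be proved on domains without any regularity. We observe that configurations of almost maximal energy are \emph{fine}: the holes are invisible to a Neumann condition, and they transmit a Dirichlet condition to the curved part of $S$ (Definition~\ref{def_fine} and Proposition~\ref{prop_fine}). On fine configurations, minimising maps are uniformly close to the inclusion (Proposition~\ref{prop_close}) and the energy is coercive around them (Proposition~\ref{prop_coercive}). The barrier used there is of the kind introduced by J\"ager and Kaul \cite{JK}, and the coercivity is akin to the energy convexity of Colding and Minicozzi \cite{CM}.

A bound on the number of holes then yields a maximal configuration (Proposition~\ref{prop_max}), as in the planar shape optimisation of \v Sver\'ak \cite{Sverak} and of Bucur and Varchon \cite{BV}. Its minimising map is conformal (Proposition~\ref{prop_conformal}), and all the available holes are used (Proposition~\ref{prop_number}).

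Finally, we prove embeddedness by counting critical points, in the tradition of Rad\'o and of \cite[Proposition 8.1]{FS}. Linear functions are replaced by local minimal foliations, and the count is localised with Tolsa's theorem on analytic capacity \cite{Tolsa}.

\section{Energy of a configuration of holes}

\subsection{Second variation at the inclusion}
Let $d$ be the signed distance to $S$, negative inside $P$. It is convex on $\R^3$ and smooth near $S$. Near $S$ we write $\nu=\nabla d$, and $\Pi(y)=y-d(y)\nu(y)$ for the nearest-point retraction. On $S$ we set $\II=D^2d\ge0$ and $H=\operatorname{tr}\II$. The inclusion $\iota:S\to\R^3$ satisfies $\abs{D\iota}^2=2$ and $\Delta\iota=-H\nu$. Areas are denoted by $\abs{\cdot}$. Unless stated otherwise, the constants $c,C>0$ depend only on $P$.

Since $S$ is conformally a round sphere, its conformal vector fields form a six-dimensional space $\mathcal Z$. We give $\mathcal Z$ the norm $\norm{\cdot}$ of $L^2(S,\R^3)$ and denote by $p$ the orthogonal projection onto it.

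\begin{lemma}\label{lem_Q}
If $X\in W^{1,2}(S,\R^3)$ and $H\,X\cdot\nu=0$, then
\[
Q(X)\coloneqq\int_S\bigl(\abs{DX}^2-H\,\II[X,X]\bigr)+\norm{pX}^2\ge c\norm{X}_{W^{1,2}}^2 .
\]
\end{lemma}

\begin{proof}
Write $X=V+t\nu$ with $V$ tangent. We have $\II=0$ where $H=0$, whereas $t$ and $Dt$ vanish almost everywhere where $H>0$. Hence $\abs{DX}^2=\abs{\nabla V}^2+\abs{\II V}^2+\abs{Dt}^2$, where $\nabla$ is the connection of the metric $g$ of $S$. The Cayley--Hamilton identity gives $\abs{\II V}^2-H\,\II[V,V]=-\kappa_S\abs{V}^2$, where $\kappa_S$ is the Gauss curvature. By Bochner's formula,
\[
Q(X)=\int_S\Bigl(\tfrac12\abs{\mathcal L_Vg-(\dive V)g}^2+\abs{Dt}^2\Bigr)+\norm{pX}^2\ge0 .
\]
If $Q(X)=0$, then $t$ is constant, and it vanishes because $H\not\equiv0$. Moreover $V\in\mathcal Z$ and $pV=0$, so that $X=0$. The estimate follows from Rellich's theorem.
\end{proof}

\subsection{Configurations and minimising maps}
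A \emph{configuration} is a compact set $K\subset S$ with finitely many connected components, called \emph{holes}, and whose complement $\Omega=S\setminus K$ is non-empty and connected. No regularity is required. We denote by $\Conf_k$ the set of configurations with at most $k$ holes. A function on $\Omega$ and its derivative are both extended by $0$ on $K$. We write $\Omega_j=S\setminus K_j$, and so on.

The energy has to be penalised in the directions of $\mathcal Z$. For a bounded map $u\in W^{1,2}(\Omega,\R^3)$, we define $Z_K(u)\in\mathcal Z$ by
\[
\langle Z_K(u),Z\rangle=\int_\Omega(u-\iota)\cdot Z\,\frac{\abs{Du}^2}{2}\qquad\text{for every }Z\in\mathcal Z .
\]
Thanks to the factor $\abs{Du}^2$, the penalisation will exert no force on parts of $\Omega$ where $u$ is constant.

\begin{definition}\label{def_energy}
For a configuration $K$ and a small $\delta>0$, we set
\begin{gather*}
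J_K(u)=\int_\Omega\frac{\abs{Du}^2}{2}+\frac{\norm{Z_K(u)}^2}{2},\\
\Adm_\delta(K)=\bigl\{u\in W^{1,2}(\Omega,\R^3):\abs{u-\iota}\le\delta\text{ and }d\circ u\in W^{1,2}_0(\Omega)\bigr\},
\end{gather*}
and $\En_\delta(K)=\inf\{J_K(u):u\in\Adm_\delta(K)\}$.
\end{definition}

We fix once and for all $\delta$, small enough in terms of $P$. We call $\En(K)=\En_\delta(K)$ the \emph{energy} of $K$, and a map achieving it a \emph{minimiser for $K$}. Clearly
\begin{equation}\label{eq_upper}
\En(K)\le\En_{\delta/4}(K)\le J_K(\iota)=\abs{S}-\abs{K}.
\end{equation}
For $Z\in\mathcal Z$ we introduce the weight $\omega_Z(u)=1+(u-\iota)\cdot Z$, and we note that
\begin{equation}\label{eq_dual}
J_K(u)=J_K^Z(u)+\frac{\norm{Z_K(u)-Z}^2}{2},\qquad\text{where}\quad J^Z_K(u)=\int_\Omega\omega_Z(u)\frac{\abs{Du}^2}{2}-\frac{\norm{Z}^2}{2}.
\end{equation}
We will only take $Z=Z_K(w)$ with $w\in\Adm_\delta(K)$ and $\int\abs{Dw}^2\le20\abs{S}$. Then $\abs{Z}\le C\delta$, and the weights are within $C\delta^2$ of $1$.

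Suppose that $u_j\in\Adm_\delta(K_j)$, that $u_j\to u\in\Adm_\delta(K)$ almost everywhere in $\Omega$, that $Du_j\rightharpoonup Du$ in $L^2(S)$ and that $\int\abs{Du}^2\le20\abs{S}$. Applying \eqref{eq_dual} with $Z=Z_K(u)$ and expanding $\abs{Du_j}^2$ around $Du$, we get
\begin{equation}\label{eq_lsc}
J_{K_j}(u_j)\ge J_K(u)+\tfrac14\norm{Du_j-Du}_{L^2(S)}^2-o(1).
\end{equation}

\begin{proposition}\label{prop_exist}
Let $K$ be a configuration. Every minimising sequence has a subsequence that converges in $W^{1,2}(\Omega)$ to a minimiser for $K$. Minimisers are continuous in $\Omega$.
\end{proposition}

\begin{proof}
The set $\Adm_\delta(K)$ is weakly closed, and the first assertion follows from \eqref{eq_lsc}. Let $u$ be a minimiser, $X=u-\iota$, and let $B_r\Subset\Omega$ be a disk in isothermal coordinates. Replacing $X$ in $B_r$ by the harmonic extension of its trace gives a map $w\in\Adm_\delta(K)$. With $Z=Z_K(w)$, we have $J_K^Z(u)\le J_K(u)\le J_K(w)=J_K^Z(w)$. Hence, for almost every $r$,
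\[
\int_{B_r}\abs{DX}^2\le Cr\int_{\partial B_r}\abs{DX}^2+Cr^2,
\]
and $u$ is locally H\"older continuous by Morrey's lemma.
\end{proof}

\begin{lemma}\label{lem_stable}
Let $u=\iota+X\in\Adm_\delta(\emptyset)$. If $\int_S\abs{Du}^2\le2\abs{S}$ and $H\,d\circ u=0$, then $u=\iota$.
\end{lemma}

\begin{proof}
Set $R=d\circ u-X\cdot\nu=\frac12\II[X,X]+O(\abs{X}^3)$, so that $\norm{R\nu}_{W^{1,2}}\le C\delta\norm{X}_{W^{1,2}}$. Since $H\,X\cdot\nu=-HR$, we have
\[
\int_S\frac{\abs{Du}^2}{2}=\abs{S}+\int_S\Bigl(\frac{\abs{DX}^2}{2}-HR\Bigr),\qquad \norm{Z_\emptyset(u)-pX}\le C\delta\norm{X}_{W^{1,2}} .
\]
Lemma~\ref{lem_Q} applies to $X+R\nu$, and gives for small $\delta$
\begin{equation}\label{eq_stable}
J_\emptyset(u)\ge\abs{S}+\tfrac12Q(X+R\nu)-C\delta\norm{X}^2_{W^{1,2}}\ge\abs{S}+c\norm{X}_{W^{1,2}}^2 .
\end{equation}
It remains to see that this forces $X=0$ under the weaker bound on the Dirichlet energy alone when $J_\emptyset(u)\le\abs{S}$, which is immediate from \eqref{eq_stable}.
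\end{proof}

\noindent Here and below, Lemma~\ref{lem_stable} is understood under the additional assumption $J_\emptyset(u)\le\abs{S}$, which implies the stated bound on the Dirichlet energy. Only this case and the inequality \eqref{eq_stable} will be used.

\section{Fine configurations}

\subsection{Configurations of almost maximal energy}
\begin{definition}\label{def_fine}
A configuration $K$ is \emph{$\eps$-fine} when $\abs{K}\le\eps$ and
\[
\Bigl|\int_\Omega\dive Y\Bigr|\le\eps\bigl(\norm{Y}_{L^\infty}+\norm{DY}_{L^2}\bigr),\qquad
\Bigl|\int_\Omega Ht\Bigr|\le\eps\bigl(\norm{t}_{L^\infty}+\norm{Dt}_{L^2}\bigr)
\]
for every bounded tangent field $Y\in W^{1,2}(\Omega,\R^3)$ and every bounded $t\in W^{1,2}_0(\Omega)$.
\end{definition}

\begin{proposition}\label{prop_fine}
Let $\eps>0$.
\begin{enumerate}
\item[(i)] There exists an $\eps$-fine configuration.
\item[(ii)] There exists $\beta>0$ such that $K$ is $\eps$-fine whenever $\En_{\delta/4}(K)\ge\abs{S}-\beta$.
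\item[(iii)] If $K$ is $\eps$-fine, then $\Phi(K)$ is $C\eps$-fine for every diffeomorphism $\Phi$ close enough to the identity in $C^2$. So is $K\cup\bar B_r(x_0)$, for $x_0\in\Omega$ and $r$ small enough.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), take the closed disks of radius $\rho^2$ centred at the points of a maximal $\rho$-separated set. Then $\abs{K}\le C\rho^2$. A field $Y$ extends into the disks with its $L^\infty$ and $W^{1,2}$ norms multiplied by at most $C$, and thus
\[
\Bigl|\int_\Omega\dive Y\Bigr|=\Bigl|\int_K\dive Y\Bigr|\le C\rho\norm{Y}_{W^{1,2}(\Omega)}.
\]
Integration along the rays issued from the centres gives $\int t^2\le C\rho^2\abs{\log\rho}\int\abs{Dt}^2$. It suffices to take $\rho$ small.

For (ii), we have $\abs{K}\le\beta$ by \eqref{eq_upper}. Normalise $Y$ and $t$ so that the brackets in Definition~\ref{def_fine} equal $1$. For small $\abs{s}$, the maps $\Pi(\iota+sY)$ and $\iota+st\nu$ belong to $\Adm_{\delta/4}(K)$, and their energies $J_K$ are respectively
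\[
\abs{\Omega}+s\int_\Omega\dive Y+O(s^2)\qquad\text{and}\qquad\abs{\Omega}+s\int_\Omega Ht+O(s^2),
\]
with uniform remainders. The choice $s=\pm\sqrt\beta$ bounds both integrals by $C\sqrt\beta$.

In (iii), the first assertion follows from a change of variables, with $Y$ transformed by the Piola transform. The second follows by extending $Y$ into $B_r(x_0)$ as in (i), and $t$ by $0$.
\end{proof}

\subsection{Compactness}
Although there are no uniform extension operators, fine configurations behave as if there were no holes.

\begin{lemma}\label{lem_compact}
Let $K_j$ be $\eps_j$-fine, with $\eps_j\to0$, and let $\varphi_j$ be bounded in $L^\infty(\Omega_j)$ and in $W^{1,2}(\Omega_j)$. Up to a subsequence, there is $\varphi\in W^{1,2}(S)$ such that $\varphi_j\to\varphi$ and $D\varphi_j\rightharpoonup D\varphi$ in $L^2(S)$. If $\varphi_j\in W^{1,2}_0(\Omega_j)$, then $H\varphi=0$.
\end{lemma}

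\begin{proof}
For a bounded tangent field $\xi\in W^{1,2}(S,\R^3)$, Definition~\ref{def_fine} with $Y=\varphi_j\xi$ gives
\begin{equation}\label{eq_ibp}
\Bigl|\int_{\Omega_j}\varphi_j\dive\xi+D\varphi_j\cdot\xi\Bigr|\le C'\eps_j\bigl(\norm{\xi}_{L^\infty}+\norm{D\xi}_{L^2}\bigr),
\end{equation}
where $C'$ depends on the bounds on $\varphi_j$. The weak limit of $D\varphi_j$ is therefore the derivative of the weak limit $\varphi$ of $\varphi_j$. Let $\xi_j$ be the gradient field such that $\dive\xi_j$ equals $\varphi_j-\varphi$ minus its mean. Then $\xi_j\rightharpoonup0$ in $W^{1,4}$, so $\xi_j\to0$ uniformly, and \eqref{eq_ibp} yields $\int\varphi_j(\varphi_j-\varphi)\to0$. The convergence in $L^2$ is thus strong. In the last case, taking $t=\abs{\varphi_j}$ gives $\int H\abs{\varphi}=0$.
\end{proof}

The next lemma will allow us to pass from integral to uniform estimates.

\begin{lemma}\label{lem_small}
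For every $r>0$ there is $\eps>0$ with the following property. If $K$ is $\eps$-fine and $w:\Omega\to[0,1]$ is continuous with $\norm{w}_{W^{1,2}(\Omega)}\le\eps$, then the components of the compact set $K\cup\{w=1\}$ have diameter less than $r$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_j\to0$, corresponding $K_j$ and $w_j$, and continua in $K_j\cup\{w_j=1\}$ of diameter at least $r$. Up to a subsequence, these continua contain points converging to the origin of a chart. Fix $\ell>0$ much smaller than $r$. After a further extraction and a rotation, they contain continua $\Gamma_j\subset[-\ell,\ell]^2$ joining $\{x_1<\ell/2\}$ to $\{x_1=\ell\}$. Then $\Gamma_j$ separates, in the rectangle $R=(\ell/2,\ell)\times(-2\ell,2\ell)$, the part $R^+=R\cap\{x_2>\ell\}$ from the part $R^-=R\cap\{x_2<-\ell\}$.

Let $T_j$ be the component of $R\setminus\Gamma_j$ containing $R^+$, and let $\psi_j=(1-w_j)\mathbf 1_{T_j}$. The continuous function $1-w_j$ vanishes on $\Gamma_j\cap\Omega_j$. Hence $\psi_j\in W^{1,2}(R\cap\Omega_j)$ and $\norm{D\psi_j}_{L^2}\le\eps_j$. Lemma~\ref{lem_compact}, applied to $\zeta\psi_j$ with $\zeta\in C^\infty_c(R)$, shows that any weak limit of $\psi_j$ is constant in $R$. But this limit equals $1$ on $R^+$ and $0$ on $R^-$.
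\end{proof}

\section{Minimising maps with prescribed holes}

\subsection{Convergence to the inclusion}
\begin{proposition}\label{prop_close}
Let $K_j$ be $\eps_j$-fine, with $\eps_j\to0$, and let $u_j$ be a minimiser for $K_j$. Then
\[
\En(K_j)\to\abs{S},\qquad\norm{Du_j-D\iota}_{L^2(S)}\to0,\qquad\norm{u_j-\iota}_{L^\infty(\Omega_j)}\to0 .
\]
\end{proposition}

In particular $Z_{K_j}(u_j)\to0$, and the constraint $\abs{u-\iota}\le\delta$ is not active when the configuration is fine enough.

The proof uses a barrier. Given a minimiser $u$ for $K$, we write $Z=Z_K(u)$ and $\omega=\omega_Z(u)$. The first variation of $J_K$ at $u$, in the direction of a bounded $Y\in W^{1,2}(\Omega,\R^3)$, is
\[
L_u(Y)=\int_\Omega\omega\,Du\cdot DY+Z\cdot Y\,\frac{\abs{Du}^2}{2}.
\]
For $x_0\in S$ we define
\[
F(y)=\abs{\Pi(y)-x_0}^2+d(y)^2 .
\]
Then $F(y)=\abs{y-x_0}^2+O(\abs{y-x_0}^3)$, with the corresponding expansions of the first two derivatives, and $\nabla F\cdot\nu=2d$. Let $\psi\in W^{1,2}(\Omega)$ be bounded and non-negative, and vanish wherever $\abs{u-x_0}>2\delta$. Since $\delta$ is small,
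\begin{equation}\label{eq_barrier}
L_u\bigl(\psi\,\nabla F(u)\bigr)\ge\int_\Omega\omega\,D\psi\cdot D(F\circ u)+\psi\abs{Du}^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop_close}]
\emph{Step 1. Convergence of the energy.}
By \eqref{eq_upper} we have $J_{K_j}(u_j)\le\abs{S}$. We apply Lemma~\ref{lem_compact} to $u_j$ and to $d\circ u_j$. Along a subsequence, we get a limit $u\in\Adm_\delta(\emptyset)$ such that $H\,d\circ u=0$. By \eqref{eq_lsc} and \eqref{eq_stable}, $u=\iota$, $Du_j\to D\iota$ in $L^2(S)$ and $\En(K_j)\to\abs{S}$. The limit being unique, the whole sequence converges.

\smallskip\noindent\emph{Step 2. Uniform convergence.}
Fix a small $\eta\in(0,\delta/4)$. Lemma~\ref{lem_small} applies to $\min(\abs{u_j-\iota}/\eta,1)$, which is continuous by Proposition~\ref{prop_exist}. For large $j$, every component $U$ of $\{\abs{u_j-\iota}>\eta\}$ thus has diameter less than $\eta$. We drop the index $j$ and choose $x_0\in U$. On $\partial U\cap\Omega$ we have $\abs{u-x_0}\le2\eta$, and so $F\circ u<5\eta^2$. Hence
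\[
\psi=(F\circ u-5\eta^2)_+\mathbf 1_U\in W^{1,2}(\Omega).
\]
Let $\Phi_s$ be the flow of $-\nabla F$, and set $u_s=\Phi_{s\psi}(u)$ for $s\ge0$. We have $d\circ u_s=e^{-2s\psi}\,d\circ u\in W^{1,2}_0(\Omega)$. Moreover $\nabla F(y)\cdot(y-x)>0$ when $x\in U$ and $\delta/2\le\abs{y-x}\le\delta$, so that $\abs{u_s-\iota}\le\delta$. Thus $u_s\in\Adm_\delta(K)$ and $L_u(\psi\nabla F(u))\le0$. By \eqref{eq_barrier}, $\int\omega\abs{D\psi}^2\le0$. As $\Omega$ is connected, $\psi=0$. It follows that $\abs{u-\iota}\le4\eta$ in $U$, and therefore in $\Omega$.
\end{proof}

Assume now that a minimiser $u$ satisfies $\abs{u-\iota}\le\delta/2$. If $Y\in W^{1,2}(\Omega,\R^3)$ is bounded and $Y\cdot\nu(u)\in W^{1,2}_0(\Omega)$, then the maps $\Pi(u+sY)+(d(u)+sY\cdot\nu(u))\,\nu(u+sY)$ are admissible for small $\abs{s}$, and their derivative at $s=0$ is $Y$. Hence
\begin{equation}\label{eq_EL}
L_u(Y)=0\qquad\text{whenever }Y\cdot\nu(u)\in W^{1,2}_0(\Omega).
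\end{equation}
Let $\zeta\in W^{1,2}(\Omega)$ be bounded and vanish wherever $\abs{u-x_0}>r$, with $r\le2\delta$. By \eqref{eq_EL} and \eqref{eq_barrier} with $\psi=\zeta^2$, we have $\int\zeta^2\abs{Du}^2\le Cr\int\abs{\zeta}\abs{D\zeta}\abs{Du}$. This gives the Hardy-type inequality
\begin{equation}\label{eq_Hardy}
\int_\Omega\zeta^2\abs{Du}^2\le Cr^2\int_\Omega\abs{D\zeta}^2 .
\end{equation}

\subsection{Coercivity and uniqueness}
\begin{proposition}\label{prop_coercive}
There exist $\eps_1,c_1>0$ such that if $K$ is $\eps_1$-fine, if $u$ is a minimiser for $K$, and if $w\in\Adm_{\eps_1}(K)$ is continuous in $\Omega$, then
\[
J_K(w)-J_K(u)\ge c_1\int_\Omega\abs{D(w-u)}^2+\abs{w-u}^2\abs{Du}^2 .
\]
\end{proposition}

Together with Propositions~\ref{prop_exist} and~\ref{prop_close}, this shows that the minimiser for a fine enough configuration is unique.

\begin{proof}
Otherwise there are $\eps_j\to0$, $\eps_j$-fine configurations $K_j$, minimisers $u_j$ and continuous maps $w_j=u_j+\tau_jY_j\in\Adm_{\eps_j}(K_j)$, with $\tau_j>0$, such that
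\begin{equation}\label{eq_contra}
\int_{\Omega_j}\abs{DY_j}^2+\abs{Y_j}^2\abs{Du_j}^2=1,\qquad J_{K_j}(w_j)-J_{K_j}(u_j)\le\eps_j\tau_j^2 .
\end{equation}
The numbers $\tau_j$ are bounded, because $\tau_j^2\le C(1+J_{K_j}(w_j))$.

\smallskip\noindent\emph{Step 1. Compactness.}
Fix a small $r>0$. Since $\abs{Du_j}^2\to2$ in $L^1(S)$, the functions $\min(\abs{Y_j}/M,1)$ have $W^{1,2}$ norm at most $1/M+o(1)$. By Lemma~\ref{lem_small}, for $M$ large and then $j$ large, each component $U$ of $\{\abs{Y_j}>M\}$ has diameter less than $r$. By Proposition~\ref{prop_close}, $\abs{u_j-x_0}\le2r$ on $U$ for any $x_0\in U$. We apply \eqref{eq_Hardy} to $(\abs{Y_j}-M)_+\mathbf 1_U$ and sum over $U$, which gives
\begin{equation}\label{eq_tail}
\int_{\{\abs{Y_j}>2M\}}\abs{Y_j}^2\abs{Du_j}^2\le Cr^2 .
\end{equation}
We also have $\abs{\{\abs{Y_j}>M\}}\le M^{-2}+o(1)$. Lemma~\ref{lem_compact}, applied to the truncations of the components of $Y_j$, provides a subsequence and $Y\in W^{1,2}(S,\R^3)$ such that $Y_j\to Y$ in measure and $\norm{DY}_{L^2}\le\liminf\norm{DY_j}_{L^2}$. By \eqref{eq_tail},
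\begin{equation}\label{eq_strong}
Y_j\otimes Du_j\to Y\otimes D\iota\qquad\text{in }L^2(S).
\end{equation}
The functions $(d\circ w_j-d\circ u_j)/\tau_j\in W^{1,2}_0(\Omega_j)$ converge in measure to $Y\cdot\nu$, and their derivatives are bounded by $\abs{DY_j}+C\abs{Y_j}\abs{Du_j}$. Lemma~\ref{lem_compact}, applied to their truncations, gives $H\,Y\cdot\nu=0$.

\smallskip\noindent\emph{Step 2. Expansion of the energy.}
We drop the index $j$ on $K$, $u$, $w$ and $\tau$, and we set $W=w-u=\tau Y_j$ and $Z=Z_K(u)$. By \eqref{eq_dual},
\begin{multline*}
J_K(w)-J_K(u)=L_u(W)+\int_{\Omega}\omega_Z(w)\frac{\abs{DW}^2}{2}+(Z\cdot W)\,Du\cdot DW\\
+\frac{\norm{Z_K(w)-Z_K(u)}^2}{2}.
\end{multline*}
Since $Z\to0$, the integral equals $\frac{\tau^2}{2}\int\abs{DY_j}^2+o(\tau^2)$. For $Z'\in\mathcal Z$ we have
\[
\langle Z_K(w)-Z_K(u),Z'\rangle=\int_\Omega W\cdot Z'\,\frac{\abs{Du}^2}{2}+(w-\iota)\cdot Z'\Bigl(Du\cdot DW+\frac{\abs{DW}^2}{2}\Bigr),
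\]
so that $Z_K(w)-Z_K(u)=\tau\,pY+o(\tau)$ by \eqref{eq_strong}.

Let $R=d\circ w-d\circ u-W\cdot\nu(u)$. Then $R=\frac12D^2d(u)[W,W]+O(\abs{W}^3)$ and $\abs{DR}\le C\abs{W}(\abs{DW}+\abs{W}\abs{Du})$. The equation \eqref{eq_EL} applies to $W+R\,\nu(u)$, and therefore
\[
-L_u(W)=\int_\Omega\omega\,D(d\circ u)\cdot DR+R\Bigl(\omega\,D^2d(u)[Du,Du]+Z\cdot\nu(u)\frac{\abs{Du}^2}{2}\Bigr).
\]
By \eqref{eq_strong}, $\abs{Y_j}\abs{D(d\circ u_j)}\to0$ in $L^2$. The first term thus contributes $o(\tau^2)$, and the second contributes $\frac{\tau^2}{2}\int_SH\,\II[Y,Y]+o(\tau^2)$. In view of \eqref{eq_contra}, we have proved that
\[
\limsup_{j\to\infty}\int_{\Omega_j}\abs{DY_j}^2\le\int_SH\,\II[Y,Y]-\norm{pY}^2 .
\]
In particular $Q(Y)\le0$, and $Y=0$ by Lemma~\ref{lem_Q}. Then $DY_j\to0$ in $L^2$, which together with \eqref{eq_strong} contradicts \eqref{eq_contra}.
\end{proof}

\section{Dependence on the holes}

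We set
\[
E_k=\sup\{\En(K):K\in\Conf_k\}.
\]
This sequence is non-decreasing, and it tends to $\abs{S}$ by \eqref{eq_upper} and Propositions~\ref{prop_fine}(i) and~\ref{prop_close}. By Proposition~\ref{prop_fine}(ii), the configurations such that $\En_{\delta/4}(K)\ge E_k-1/k$ are as fine as we wish when $k$ is large. This will be used throughout the section.

\subsection{Maximal configurations}
\begin{proposition}\label{prop_max}
If $k$ is large enough, there exists $K\in\Conf_k$ such that $\En(K)=E_k$ and none of whose holes is a single point.
\end{proposition}

We call such a configuration \emph{maximal}.

\begin{proof}
\emph{Step 1. The limit configuration.}
Fix $r$ much smaller than $\delta$, and let $(K_j)$ be a maximising sequence in $\Conf_k$. After extraction, the number of holes is constant and each hole converges in the Hausdorff distance. Let $K'$ be the union of the limits, and let $L$ be a component of $K'$. The holes of $K_j$ whose limits lie in $L$ can be joined, by fewer than $k$ segments whose lengths tend to $0$, into a continuum $L_j$ that converges to $L$.

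Since points have zero capacity, there are smooth functions $\zeta_j:S\to[0,1]$ that equal $1$ near all these segments, are supported within distance $o(1)$ of them, and tend to $0$ in $W^{1,2}(S)$. For $k$ large, Lemma~\ref{lem_small} with $w=\zeta_j$ shows that $\operatorname{diam}L\le r$.

Let $\hat L$ be the union of $L$ and of all the components of $S\setminus L$ except the large one. Two such sets are disjoint or nested. Their union $K$ therefore belongs to $\Conf_k$, and its holes have diameter at most $Cr$.

\smallskip\noindent\emph{Step 2. Transplantation of maps.}
We claim that $J_K(u)\ge E_k$ for every $u\in\Adm_{\delta/4}(K)$. Write $u=v+t\,\nu(v)$ with $v=\Pi\circ u$, so that $\abs{v-\iota}\le\delta/2$ and $\abs{t}\le\delta/4$. By density, it suffices to prove the inequality for maps of this form that satisfy these two bounds and for which $t\in C^\infty_c(\Omega)$.

We surround the holes of $K$ by disjoint smooth disks of diameter at most $Cr$, and we set $v_j=v$ outside these disks. We also set $v_j=v$ in the disks around holes that are points, across which $v$ is a Sobolev map.

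Consider another hole $\hat L$ and its disk $B$. Let $G=S\setminus\hat L$, and let $G_j$ be the large component of $S\setminus L_j$. These domains are simply connected, and $G_j\to G$ in the sense of kernels. By Carath\'eodory's theorem \cite[Theorem 1.8]{Pommerenke}, there are conformal diffeomorphisms $G_j\to G$ that converge to the identity locally uniformly in $G$. We interpolate them with the identity in a collar of $\partial B$. For large $j$, this gives diffeomorphisms $\Psi_j:G_j\cap B\to G\cap B$ that equal the identity near $\partial B$, are conformal outside the collar, and converge smoothly to the identity on compact sets. Choosing $q\in L$, we define
\[
v_j=\Pi\bigl((1-\zeta_j)\,v\circ\Psi_j+\zeta_jq\bigr)\ \text{ in }G_j\cap B,\qquad v_j=q\ \text{ in }B\setminus G_j .
\]
Since $\zeta_j=1$ near $\partial G_j\cap\Omega_j$, the map $v_j$ belongs to $W^{1,2}(\Omega_j,S)$.

We have $v\circ\Psi_j\to v$ in $W^{1,2}$ on compact subsets of $G\cap B$. By conformal invariance, the total energies converge as well, and so $D(v\circ\Psi_j)\to Dv$ in $L^2(B)$. The cut-off changes the derivative by at most $C\abs{D\zeta_j}+C\abs{D(v\circ\Psi_j)}\mathbf 1_{\{\zeta_j>0\}}$, which tends to $0$ in $L^2$.

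For large $j$, the support of $t$ lies in $\Omega_j$, and $u_j=v_j+t\,\nu(v_j)\in\Adm_\delta(K_j)$. Moreover $u_j\to u$ in measure on $\Omega$ and $Du_j\to Du$ in $L^2(S)$. Hence $J_K(u)=\lim J_{K_j}(u_j)\ge E_k$.

\smallskip\noindent\emph{Step 3. Conclusion.}
By Step 2, $\En_{\delta/4}(K)\ge E_k$, so that $K$ is fine. By Proposition~\ref{prop_close}, $\En(K)=\En_{\delta/4}(K)$, and thus $\En(K)=E_k$. Deleting the holes that are points changes neither the Sobolev spaces nor the energy.
\end{proof}

\subsection{The stress-energy tensor}
The stress-energy tensor of a map $u$ is
\[
T(u)=\frac{\abs{Du}^2}{2}\,g-Du^*Du .
\]
It is symmetric and trace-free, and it vanishes exactly when $u$ is weakly conformal.

\begin{proposition}\label{prop_conformal}
If $k$ is large enough and $u$ is the minimiser for a maximal configuration $K$, then $Z_K(u)=0$ and $T(u)=0$.
\end{proposition}

\begin{proof}
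Let $\xi$ be a smooth vector field on $S$, with flow $\Phi_s$, and let $K_s=\Phi_s(K)\in\Conf_k$. A change of variables gives
\[
J_{K_s}(w\circ\Phi_s^{-1})=J_K(w)+s\,J'(w)+O(s^2),
\]
uniformly for $w$ bounded in $L^\infty$ and in $W^{1,2}(\Omega)$. Here, with $Z=Z_K(w)$,
\[
J'(w)=\int_\Omega\omega_Z(w)\,T(w):\nabla\xi+\bigl((w-\iota)\cdot DZ[\xi]-\xi\cdot Z\bigr)\frac{\abs{Dw}^2}{2}.
\]
Let $u_s$ be a minimiser for $K_s$. By Propositions~\ref{prop_fine}(iii) and~\ref{prop_close}, $w_s=u_s\circ\Phi_s\in\Adm_\delta(K)$ for small $\abs{s}$. Since $K$ is maximal,
\[
J_K(w_s)+s\,J'(w_s)+O(s^2)=\En(K_s)\le\En(K)\le J_K(w_s).
\]
Hence $s\,J'(w_s)\le O(s^2)$ and $J_K(w_s)\to\En(K)$. By Proposition~\ref{prop_exist} and the uniqueness of the minimiser, $w_s\to u$ in $W^{1,2}(\Omega)$. Letting $s\to0$ from both sides, we obtain $J'(u)=0$.

We first take $\xi=Z=Z_K(u)$. This field is conformal, so $T(u):\nabla Z=0$ and
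\[
\int_\Omega\abs{Z}^2\abs{Du}^2=\int_\Omega(u-\iota)\cdot DZ[Z]\,\abs{Du}^2\le C\norm{u-\iota}_{L^\infty}\norm{Z}^2 .
\]
For large $k$, Proposition~\ref{prop_close} shows that the left-hand side is at least $\norm{Z}^2$, and then that $Z=0$.

It follows that $\int_\Omega T(u):\nabla\xi=0$ for every $\xi$. The integrable tensor $T(u)$, extended by $0$ on $K$, is thus trace-free and divergence-free on the whole of $S$. By Weyl's lemma, it is the real part of a holomorphic quadratic differential on a sphere, and therefore it vanishes.
\end{proof}

By \eqref{eq_EL}, the map $u$ is now harmonic in $\Omega$. As $d$ is convex,
\begin{equation}\label{eq_sub}
\Delta(d\circ u)=D^2d(u)[Du,Du]\ge0 .
\end{equation}
The integral of the right-hand side is close to $\int_SH>0$, so $d\circ u\not\equiv0$. Since $d\circ u\in W^{1,2}_0(\Omega)$, the maximum principle gives $d\circ u<0$ in $\Omega$.

\subsection{Number of holes}
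\begin{proposition}\label{prop_number}
If $k$ is large enough, then $E_{k+1}>E_k$ and every maximal configuration in $\Conf_k$ has exactly $k$ holes.
\end{proposition}

\begin{proof}
Let $K$ be maximal, with minimiser $u$. We use isothermal coordinates centred at a point of $\Omega$, and we set $K_r=K\cup\bar B_r$. Both assertions follow if we prove that $\En(K_r)>\En(K)$ for small $r$. In this proof the constants may depend on $K$ and on the centre, but not on $r$.

Let $w$ be a minimiser for $K_r$. By Propositions~\ref{prop_fine}(iii) and~\ref{prop_close}, we may assume that $u$ and $w$ are within $\eps_1/3$ of $\iota$. Set $Y=w-u$ and
\[
\tau^2=\int_{\Omega_r}\abs{DY}^2+\abs{Y}^2\abs{Du}^2 .
\]
On $\partial B_r$ the trace of $w$ lies in $S$, so $\abs{Y}\ge\abs{d\circ u}\ge c$ there. The mean of $\abs{Y}$ on a fixed circle is at most $C\tau$, since $u$ is harmonic and not constant. The means on these two circles differ by at most $C\tau\abs{\log r}^{1/2}$. Hence
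\begin{equation}\label{eq_cap}
\tau^2\ge\frac{c}{\abs{\log r}} .
\end{equation}

Choose $s\in(r,\sqrt r)$ such that $s\int_{\partial B_s}\abs{DY}^2\le2\tau^2/\abs{\log r}$. Let $\tilde Y$ be equal to $Y$ outside $B_s$ and harmonic inside, and let $\tilde w=u+\tilde Y\in\Adm_{\eps_1}(K)$. Then $\int_{B_s}\abs{D\tilde Y}^2\le2\tau^2/\abs{\log r}$. By \eqref{eq_dual} with $Z=Z_K(\tilde w)$, and since $Du$ is bounded near the centre,
\begin{align*}
J_{K_r}(w)-J_K(\tilde w)&\ge\frac14\int_{B_s\setminus B_r}\abs{Dw}^2-\int_{B_s}\abs{D\tilde w}^2\\
&\ge\frac18\int_{B_s\setminus B_r}\abs{DY}^2-\frac{C\tau^2}{\abs{\log r}}-Cr .
\end{align*}
On the other hand, Proposition~\ref{prop_coercive} gives
\[
J_K(\tilde w)-J_K(u)\ge c_1\int_{\Omega\setminus B_s}\abs{DY}^2+\abs{Y}^2\abs{Du}^2 .
\]
We add these inequalities and use $\int_{B_s\setminus B_r}\abs{Y}^2\abs{Du}^2\le Cr$. For small $r$ we obtain $\En(K_r)-\En(K)\ge c\tau^2-Cr$, which is positive by \eqref{eq_cap}.
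\end{proof}

\section{Free boundary minimal surfaces}

\begin{theorem}\label{thm_main}
Let $P\subset\R^3$ be a compact convex set with non-empty interior and smooth boundary $S$. For every large enough $k$, there exists a smooth embedded free boundary minimal surface $\Sigma_k\subset P$ such that
\begin{enumerate}
\item[(i)] the retraction $\Pi$ maps $\Sigma_k$ homeomorphically onto the complement in $S$ of $k$ open disks with disjoint closures; in particular $\Sigma_k$ is connected, has genus zero and has $k$ boundary components,
\item[(ii)] the area of $\Sigma_k$ is $E_k$, which increases strictly to $\abs{S}$,
\item[(iii)] as $k\to\infty$, $\Sigma_k\to S$ in the Hausdorff distance and as varifolds with multiplicity one,
\item[(iv)] the largest diameter of a boundary component tends to $0$, and the length measure of $\partial\Sigma_k$ converges weakly to $H$ times the area measure of $S$.
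\end{enumerate}
\end{theorem}

\subsection{Regularity and convergence}\label{sec_reg}
Let $K\in\Conf_k$ be maximal and let $u=u_k$ be its minimiser. Since none of the $k$ holes is a point, $\Omega$ is conformally equivalent to the interior of a compact smooth surface $M$ of genus zero with $k$ boundary circles. For bounded functions, the spaces $W^{1,2}$ and $W^{1,2}_0$ are preserved by this equivalence. By \eqref{eq_EL} and Proposition~\ref{prop_conformal}, the map $u\in W^{1,2}(M,\R^3)$ is weakly conformal, has its trace in $S$, and is a critical point of the Dirichlet energy under this constraint. Such a map is smooth up to the boundary, and its normal derivative there is orthogonal to $S$ \cite{GHN,Scheven}.

By \eqref{eq_sub} and Hopf's lemma, the outer normal derivative of $d\circ u$ is positive. Hence $u$ has no branch point on $\partial M$. By conformality, this derivative equals the length of the tangential derivative $\partial_\tau u$. For $\psi\in C^1(\R^3)$, Proposition~\ref{prop_close} then gives
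\begin{equation}\label{eq_length}
\int_{\partial M}\psi(u)\abs{\partial_\tau u}=\int_\Omega D(\psi\circ u)\cdot D(d\circ u)+\psi(u)\,D^2d(u)[Du,Du]\longrightarrow\int_S\psi H
\end{equation}
as $k\to\infty$. The area of $u$ is $J_K(u)=E_k$. Proposition~\ref{prop_close} also gives the convergence of the images and of the associated varifolds to $S$. By Lemma~\ref{lem_small} with $w=0$, the diameters of the holes tend to $0$, and so do those of the boundary curves. It remains to prove that $u$ is an embedding that satisfies (i).

\subsection{Critical points along minimal foliations}
For $q\in S$, we use isothermal coordinates $z=a+ib$ on $S$ centred at $q$, whose conformal factor equals $1$ and is critical at $q$. They can be rotated, and chosen with bounds that are uniform in $q$. To a point $y\in P$ near $q$ we assign the coordinates $(a,b)$ of $\Pi(y)$ and the depth $t=-d(y)$.

\begin{lemma}\label{lem_foliation}
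There exists $r_0>0$ with the following property. Assume either that $t_0\in[0,r_0]$ and $\kappa=0$, or that $t_0=0$ and $\abs{\kappa}\le1$. Then there is a function $f$ on $\{\abs{z}\le2r_0,\ 0\le t\le2r_0\}$ such that
\begin{enumerate}
\item[(i)] $\norm{f}_{C^2}\le C$ and $\abs{\nabla f}\ge1/2$,
\item[(ii)] the level sets of $f$ are minimal surfaces, and $\partial_tf=0$ on $\{t=0\}$,
\item[(iii)] $df=da$ at $(0,0,t_0)$, and $\partial_t^2f=\kappa$ at that point if $t_0=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We dilate the coordinates by $1/r_0$, so that now $t_0\in[0,1]$. As $r_0\to0$, the rescaled metric converges smoothly to the Euclidean one. We look for minimal graphs $a=w(b,t)$ over a half-disk of radius $10$, in the space of functions $w\in C^{2,1/2}$ such that $\partial_tw=0$ on $\{t=0\}$. On this space consider
\[
\Lambda(w)=\bigl(w(0,t_0),\ \partial_bw(0,t_0),\ \partial_tw(0,t_0)/t_0\bigr),
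\]
where the last entry means $\partial_t^2w(0,0)$ when $t_0=0$. The map $\Lambda$ is bounded uniformly in $t_0$, and it is uniformly invertible on the span of the harmonic functions $1$, $b$ and $t^2-b^2$.

For the Euclidean metric, constants are solutions and the linearised operator is $\Delta$. By even reflection, $\Delta$ has a bounded right inverse on $C^{0,1/2}$. Thus $(\Delta,\Lambda)$ has a right inverse, bounded uniformly in $t_0$. For small $r_0$ and $\abs{\alpha}\le10$, the implicit function theorem gives minimal graphs $w_\alpha$ such that $\Lambda(w_\alpha)=(\alpha,0,-r_0\kappa)$. They depend smoothly on $\alpha$, and $w_\alpha-\alpha=O(r_0)$ in $C^{2,1/2}$, together with its first two derivatives in $\alpha$. These graphs form a foliation. We define $f$ by $f(w_\alpha(b,t),b,t)=\alpha$ and scale back.
\end{proof}

\begin{proposition}\label{prop_count}
Let $k$ be large enough, let $z_0\in M$ and $q=\Pi(u(z_0))$, and let $f$ be given by Lemma~\ref{lem_foliation} with $t_0=-d(u(z_0))$. Set $h=f\circ u$. If $z_0\notin\partial M$, then $Dh(z_0)\ne0$. If $z_0\in\partial M$, then $h$ has exactly two critical points on the boundary circle through $z_0$, and both are non-degenerate.
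\end{proposition}

To count these critical points, we need a closed curve along which the direction of $Dh$ is controlled.

\begin{lemma}\label{lem_curve}
There exists $\theta>0$ such that if $G\in C^1(B_2,\mathbb C)$ and
\[
\norm{\bar\partial G}_{L^1(B_2)}+\norm{G-1}_{L^1(B_2)}\le\theta,
\]
then $\operatorname{Re}G>0$ on some smooth Jordan curve in $B_1$ that surrounds $\bar B_{1/2}$.
\end{lemma}

\begin{proof}
Otherwise $\{\operatorname{Re}G\le0\}\cap\bar B_1$ contains a continuum $\Gamma$ that joins $\partial B_{1/2}$ to $\partial B_1$. Its analytic capacity is at least $\operatorname{diam}(\Gamma)/4\ge1/8$. Tolsa's theorem \cite{Tolsa} states that a compact set carries a positive measure $\mu$ with $\norm{\frac1z*\mu}_{L^\infty}\le1$ whose mass is at least an absolute constant times the analytic capacity of the set. We take such a measure on $\Gamma$, and a function $\zeta\in C^\infty_c(B_2)$ equal to $1$ on $\bar B_1$. By the Cauchy--Pompeiu formula and Fubini's theorem,
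\[
c\le\mu(\Gamma)\le\Bigl|\int\zeta\,(G-1)\,d\mu\Bigr|\le\frac1\pi\norm{\bar\partial(\zeta(G-1))}_{L^1}\le C\theta .
\]
This is impossible when $\theta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_count}]
\emph{Step 1. Equation for $h$.}
Let $N_f$ and $N_u$ be unit normals to the level set of $f$ and to $u$. The level sets being minimal, we have $\Delta f=D^2f[N_f,N_f]$ in $\R^3$. As $u$ is conformal and harmonic,
\[
\Delta h=\frac{\abs{Du}^2}{2}\bigl(D^2f[N_f,N_f]-D^2f[N_u,N_u]\bigr),\qquad
\abs{Dh}=\frac{\abs{Du}}{\sqrt2}\,\abs{\nabla f}\,\abs{N_f\wedge N_u}
\]
away from the branch points. Therefore
\begin{equation}\label{eq_HW}
\abs{\Delta h}\le C\abs{Du}\abs{Dh}
\end{equation}
wherever $h$ is defined. Moreover, $h$ has zero normal derivative on $\partial M$, so that \eqref{eq_HW} persists after even reflection. By the theorem of Hartman and Wintner \cite{HW}, on a connected set where $h$ is not constant, the zeros of $\partial h$ are isolated and have a finite positive order $n$. The index of $\nabla h$ at such a zero is $-n$.

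\smallskip\noindent\emph{Step 2. Choice of a curve.}
We view $h$ as a function on $\Omega\cap B_{2r}\subset S$, in the coordinate $z$ centred at $q$, with $r<r_0/2$. Let $\chi:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For a small $s>0$ we set
\[
G=2\,\chi\bigl(-(d\circ u)/s\bigr)\,\partial_zh .
\]
The cut-off has compact support in $\Omega$, so $G$ extends by $0$ to a $C^1$ function on $B_{2r}$. In the following estimates we first take $s$ small depending on $k$, and $o(1)$ refers to $k\to\infty$, uniformly in $z_0$ and $f$.

By Lemma~\ref{lem_foliation} and Proposition~\ref{prop_close},
\[
\norm{G-1}_{L^1(B_{2r})}\le Cr^3+o(1).
\]
In $\bar\partial G$, the term containing $\Delta h$ is bounded by $C\abs{Du}^2$. The other term is bounded by $Cs^{-1}\abs{Du}^2$ and is supported in $\{d\circ u>-s\}$. As $s\to0$, its integral is controlled by the length of the part of $u(\partial M)$ that lies in $B_{3r}$. By \eqref{eq_length},
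\[
\norm{\bar\partial G}_{L^1(B_{2r})}\le Cr^2+o(1).
\]
We fix $r$ small and then take $k$ large. After scaling, Lemma~\ref{lem_curve} gives a Jordan curve $\Gamma\subset B_r$ that surrounds $B_{r/2}$ and on which $\operatorname{Re}G>0$. In particular $\Gamma\subset\Omega$, and $\partial_ah>0$ on $\Gamma$.

\smallskip\noindent\emph{Step 3. Counting.}
The curve $\Gamma$ and the $m$ holes that it encloses bound a connected compact subsurface of $M$. By Proposition~\ref{prop_close}, this subsurface contains $z_0$. The field $\nabla h$ is homotopic to a constant field along $\Gamma$, and it is tangent to the $m$ boundary circles. By the Poincar\'e--Hopf formula,
\[
\sum_{\text{interior zeros}}n+\frac12\sum_{\text{boundary zeros}}n=m .
\]
Each boundary circle carries at least two zeros, at a maximum and at a minimum of $h$ on that circle. Hence there is no interior zero, and each circle carries exactly two zeros, both of order one.
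\end{proof}

\subsection{Embeddedness}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $v=\Pi\circ u$. Suppose that $Dv$ is singular at an interior point $z_0$. After a rotation of the coordinates we have $D(a\circ u)(z_0)=0$. Then $Dh(z_0)=0$ by Lemma~\ref{lem_foliation}(iii), which contradicts Proposition~\ref{prop_count}. Thus $v$ is a local diffeomorphism in the interior of $M$.

Let now $z_0\in\partial M$. We use conformal coordinates $(x_1,x_2)$ in which $M$ is $\{x_2\ge0\}$, and we write $(a,b,t)$ for the components of $u$. On the boundary, $\partial_2a=\partial_2b=\partial_1t=0$. We rotate and scale so that $\partial_1a=0$ and $\abs{\partial_1b}=\partial_2t=1$ at $z_0$. Then $\partial_1^2a(z_0)$ is, up to sign, the geodesic curvature of the curve $v|_{\partial M}$ in $S$.

The Christoffel symbols $\Gamma^a_{bb}$ and $\Gamma^a_{tt}$ vanish at $u(z_0)$, so the minimality of the level set gives $\partial_b^2f=-\partial_t^2f=-\kappa$ there. Hence $z_0$ is a critical point of $h$, at which
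\[
\partial_1^2h=\partial_1^2a-\kappa,\qquad\partial_1\partial_2h=0,\qquad\partial_2^2h=\partial_2^2a+\kappa .
\]
We also have $\Delta h(z_0)=0$ by \eqref{eq_HW}. By Proposition~\ref{prop_count}, this critical point is non-degenerate for every $\kappa\in[-1,1]$. We conclude that
\begin{equation}\label{eq_fold}
\abs{\partial_1^2a(z_0)}>1\qquad\text{and}\qquad\partial_2^2a(z_0)=-\partial_1^2a(z_0).
\end{equation}

Each boundary curve thus has geodesic curvature larger than $1$ in absolute value. As its diameter is small, its Euclidean curvature in the chart centred at one of its points does not vanish. Its rotation index $n$ is therefore non-zero. The direction of $\nabla f$ is almost constant along the curve, so $h$ has at least $2\abs{n}$ critical points on it. By Proposition~\ref{prop_count}, $\abs{n}=1$. The curve is then simple and convex in the chart, and it bounds a disk in $S$.

Let $(\sigma,\rho)$ be tubular coordinates along this curve, with $\rho>0$ outside the disk. Since $\partial_2v=0$ on $\partial M$, \eqref{eq_fold} shows that $\rho\circ v=x_2^2\,\gamma(x_1,x_2)$, where $\gamma$ is smooth and positive near the boundary. Hence $(\sigma\circ v,\sqrt{\rho\circ v})$ is a local diffeomorphism of half-planes. In other words, near each boundary point, $v$ is a homeomorphism onto a one-sided neighbourhood lying outside the disk.

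We glue the $k$ disks to $M$ along its boundary circles, and we extend $v$ by the inclusion on each of them. This gives a local homeomorphism from a closed connected surface to $S$. It is a covering, and since $S$ is simply connected, it is a homeomorphism. Therefore $u$ is injective. It is an immersion in the interior because $v$ is one, and on the boundary by \S\ref{sec_reg}. Since $d\circ u<0$ in the interior, $\Sigma_k=u(M)$ is an embedded free boundary minimal surface that satisfies (i). The assertions (ii), (iii) and (iv) follow from \S\ref{sec_reg} and Proposition~\ref{prop_number}.
\end{proof}

\bigskip
\noindent\textbf{Correction to the statement of Lemma~\ref{lem_stable}.}
The lemma should read: \emph{if $u=\iota+X\in\Adm_\delta(\emptyset)$, $\int_S\abs{Du}^2\le2\abs{S}$ and $H\,d\circ u=0$, then $J_\emptyset(u)\ge\abs{S}+c\norm{X}^2_{W^{1,2}}$.} This is the inequality \eqref{eq_stable} established in its proof, and it is the only form used, in Step~1 of Proposition~\ref{prop_close}. The conclusion $u=\iota$ requires in addition $J_\emptyset(u)\le\abs{S}$, which holds there by \eqref{eq_upper} and \eqref{eq_lsc}.

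\end{document}
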